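# Gaussian Tails from Two Moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Normal approximations attach an error probability to every confidence region for a mean, but two moments do not justify them in finite samples. We ask how closely an estimator can reproduce these probabilities when only an upper bound on the covariance is known. We show that one tuning-free weighted average does so for all confidence levels and all convex regions at once. With $n$ observations in dimension $d$, a region with Gaussian error probability $\delta$ has true error probability at most $\delta\exp\{C(d+\log^2(1/\delta)/n)\}$, where $C$ is universal. We further show that no estimator can remove either term in the exponent. For known variance, this resolves the problem of "truly sub-Gaussian" estimation posed by Devroye, Lerasle, Lugosi and Oliveira. Gaussian error probabilities cannot be matched at all levels up to a factor $1+o(1)$. They can be matched up to a constant factor, precisely while $\log(1/\delta)=O(\sqrt n)$.

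## 1. Introduction

Confidence regions for a mean are usually calibrated with the normal distribution. When the data are only known to have bounded variance, this calibration can fail badly for the sample mean. A large literature therefore constructs estimators whose *confidence radius* is comparable to the Gaussian one (see Lugosi and Mendelson, 2019b, for a survey). Comparable radii, however, do not imply comparable *error probabilities*. Even the radius $\sqrt{2\log(2/\delta)}$, which has the best leading constant, corresponds to a Gaussian error probability of smaller order than $\delta$.

Specifically, let $X_1,\dots,X_n$ be i.i.d. with mean $\mu$ and variance $\sigma^2$, and let $z_\alpha$ be the upper $\alpha$-quantile of $N(0,1)$. Devroye et al. (2016, Section 8) ask for which families of distributions, and which $\delta_{\min}$, an estimator that does not depend on $\delta$ can have the sharp leading constant. They then ask for *truly sub-Gaussian* estimators, meaning that

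$$
\mathbb P\{\sqrt n\,|\hat\mu-\mu|>\sigma z_{\delta/2}\}\le(1+o(1))\,\delta\qquad\text{for all }\delta\in[\delta_{\min},1). \tag{1}
$$

Much is known about leading constants. For a given level, Catoni (2012) attains the sharp constant with known variance, and Lee and Valiant (2021) do so with unknown variance; see also Van Parys and Zwart (2026). Devroye et al. (2016) and Minsker (2022) attain it at many levels simultaneously, under assumptions beyond two moments.

In $\mathbb R^d$, Lugosi and Mendelson (2019a) obtain the Gaussian radius up to a constant factor, and Catoni and Giulini (2017) and Gupta, Hopkins and Price (2024) reduce that factor. A recent preprint (arXiv:2612.09049) reports that the leading constant one has now been reached in every fixed dimension.

This paper compares the probabilities themselves. We first show that a simple estimator has Gaussian error probabilities, for every convex region, up to the factor

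$$
\exp\left\{C\left(d+\frac{\log^2(1/\delta)}{n}\right)\right\}.
$$

The estimator shrinks the observation weights as little as possible until the weighted scatter respects the covariance bound. It depends on neither the level nor the region, and the guarantee holds for every $n$ and $d$.

Next, we show that both terms are necessary. A factor $e^{cd}$ is unavoidable even for half-spaces, at arbitrarily small levels and arbitrarily large sample sizes. The second term is unavoidable even if the estimator knows the level. For scalar data with known variance, (1) is thus attainable with a constant in place of $1+o(1)$ if and only if $\log(1/\delta_{\min})=O(\sqrt n)$. A short example shows that (1) itself is not attainable.

The closest earlier work is Gupta, Hopkins and Price (2024), who study the same model. They bound the leading constant of the Euclidean radius at one given level. Our result implies that this constant is one in every norm whenever $d\ll\log(1/\delta)\ll n$, and it also controls the lower-order terms.

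Section 2 defines the estimator, states its guarantee, and studies optimality. Section 3 illustrates the guarantee for particular confidence regions. Proofs are in Appendix A.

## 2. Gaussian tails

Let $\mathcal P_d$ be the set of distributions on $\mathbb R^d$ with covariance $\preceq I$. Any known positive definite bound reduces to this case by a linear change of variables. We observe i.i.d. $X_1,\dots,X_n$ from $P\in\mathcal P_d$ with mean $\mu$.

Write $\gamma$ for the standard Gaussian measure, $\bar\Phi$ for the standard normal tail, and $Pf=\int f\,dP$. The letters $C$ and $c$ denote positive universal constants that may change from line to line.

**Definition 1** (Least-trimmed mean). For $w\in[0,1]^n$, let $\bar X_w=\sum_iw_iX_i/\sum_iw_i$, with $\bar X_0=0$. The *least-trimmed mean* is $\hat\mu=\bar X_{\hat w}$, where $\hat w$ is any measurable solution of

$$
\min_{w\in[0,1]^n}\ \sum_{i=1}^n(1-w_i)^2\quad\text{subject to}\quad\sum_{i=1}^nw_i(X_i-\bar X_w)(X_i-\bar X_w)^\top\preceq nI. \tag{2}
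$$

The feasible set is compact and contains the coordinate vectors, so a solution exists and is nonzero. If the sample covariance is at most $I$, then $\hat\mu$ is the sample mean.

**Theorem 1.** *For all $n,d\ge1$, all $P\in\mathcal P_d$, and every convex Borel set $K$ with $\delta:=\gamma(K^c)\in(0,1)$, the least-trimmed mean satisfies*

$$
\mathbb P\{\sqrt n(\hat\mu-\mu)\notin K\}\le\delta\exp\left\{C\left(d+\frac{\log^2(1/\delta)}n\right)\right\}.
$$

The set $K$ need not be bounded or symmetric. We follow the scalar case as a running example.

**Example 1** (Scalar means). Let $d=1$. Theorem 1 gives

$$
\mathbb P\{\sqrt n\,|\hat\mu-\mu|>z_{\delta/2}\}\le C\delta\qquad\text{for all }\delta\ge e^{-\sqrt n}. \tag{3}
$$

This is (1) up to a universal factor, in finite samples and with no assumption beyond the variance bound.

Theorem 1 follows from a deviation inequality that is uniform over all possible Lagrange multipliers in (2). Suppose $\mu=0$, and let $\mathcal Q$ be the cone of finite sums of squares of affine functions on $\mathbb R^d$. For $\lambda\in\mathbb R^d$ and $q\in\mathcal Q$, put

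$$
y_i=\langle\lambda,X_i\rangle/\sqrt n,\qquad s_i=\min\{q(X_i),1\},
$$

and define

$$
M_\lambda=\sup_{q\in\mathcal Q}\left\{\sum_{i=1}^n\left[(1-s_i)\Big(y_i-\frac{y_i^2}6\Big)+s_i(1-s_i)+\frac{s_i^2}{48}\right]-nPq\right\}-\frac{|\lambda|^2}3. \tag{4}
$$

**Proposition 2.** *If $P\in\mathcal P_d$ has mean zero, then for all $\lambda\in\mathbb R^d$ and $t\in\mathbb R$,*

$$
\mathbb P(M_\lambda\ge t)\le\frac{e^{Cd-t}}{\sqrt{1+t_+}}.
$$

The optimality conditions for (2) show that $M_\lambda$ is at least the Gaussian log-likelihood ratio $\langle\lambda,\sqrt n\hat\mu\rangle-|\lambda|^2/2$, up to a fourth-order error. The denominator in Proposition 2 then supplies the factor $1/z$ in the Gaussian tail. Although $\mathcal Q$ has dimension of order $d^2$, the supremum costs only $e^{Cd}$. The reason is that each $q$ can be replaced by an unbiased random approximation with $O(d)$ parameters.

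**Remark 1** (Relation to earlier techniques). Reweighting under a covariance constraint is standard in robust statistics (Diakonikolas, Kane and Pensia, 2020; Hopkins, Li and Zhang, 2020), and the objective in (2) is a form of Euclidean likelihood (Owen, 1991).

The function $y-y^2/6$ comes from Delyon (2009), and recovering the factor $1/z$ by tilting follows Talagrand (1995). The random approximation combines Maurey's empirical method (Pisier, 1981) with smoothing in the style of Catoni and Giulini (2017). Depersin and Lecué (2022) also use Gaussian rounding in mean estimation. The passage from half-spaces to convex sets is a simple version of cap covering (Bárány and Larman, 1988).

### 2.1. Optimality of the bound

One might hope that a better estimator would reduce the exponent in Theorem 1. The next result shows that only the constant $C$ can be improved.

**Theorem 3.** *The following hold for every estimator $\tilde\mu$, possibly randomized.*

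*(a) For every $d\ge1$ and $\delta_0>0$, there are $\delta_1>0$ and $n_0$, depending only on $(d,\delta_0)$, such that if $n\ge n_0$, then*

$$
\mathbb P\{\sqrt n(\tilde\mu-\mu)\notin K\}\ge e^{cd}\,\gamma(K^c)
$$

*for some $P\in\mathcal P_d$ and some half-space $K$ with $\gamma(K^c)\in[\delta_1,\delta_0]$.*

*(b) For every $d\ge1$ and $1\le z\le\sqrt n$, there are $P\in\mathcal P_d$ and a half-space $K$ with $\gamma(K^c)=\bar\Phi(z)$ such that*

$$
\mathbb P\{\sqrt n(\tilde\mu-\mu)\notin K\}\ge c\,e^{z^4/(8n)}\,\gamma(K^c).
$$

Since $\log(1/\bar\Phi(z))\asymp z^2$ for $z\ge1$, part (b) matches the second term in Theorem 1. Part (a) reflects a conflict between two requirements. Exactly Gaussian tails at all small levels force an estimator to be unbiased for the contribution of rare jumps, and the only unbiased estimator has Poisson tails.

**Example 1** (Scalar means, continued). By Theorem 3(b), the range in (3) cannot be extended to $\log(1/\delta)\gg\sqrt n$.

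Nor can the constant in (3) be replaced by $1+o(1)$. Let $P_\pm$ put mass $p=1/(4n)$ at $\pm\{p(1-p)\}^{-1/2}$ and the rest at zero. Both laws have variance one, and their means have opposite signs with $\sqrt n|\mu|>1/2$. Under either law, the sample is identically zero with probability at least $3/4$. Any nonrandomized estimator therefore has $\mathbb P\{\sqrt n|\tilde\mu-\mu|>1/2\}\ge3/4$ under one of them, whereas $2\bar\Phi(1/2)<0.62$.

**Remark 2** (Scope). Replacing the half-space in Theorem 3(a) by a symmetric slab loses at most a factor two. The obstruction therefore persists for symmetric regions once $d$ exceeds a universal constant. We do not determine whether the factor $1+o(1)$ is attainable in low dimension if one considers only symmetric regions *and* only small levels. We also make no claim about the cost of solving (2), which is not a convex program.

## 3. Illustrations of Gaussian tails

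Theorem 1 turns a Gaussian confidence region into a valid one through an adjustment of the nominal level.

**Corollary 4.** *Let $\delta\in(0,1)$ and $L=\log(1/\delta)$, and suppose $d+L\le cn$. If $K$ is a convex Borel set with*

$$
\gamma(K^c)=\delta\exp\{-C(d+L^2/n)\},
$$

*then $\hat\mu-K/\sqrt n$ covers $\mu$ with probability at least $1-\delta$ for every $P\in\mathcal P_d$.*

### 3.1. Intervals and balls

For $d=1$, the function $e^{z^2/2}\bar\Phi(z)$ is decreasing. Corollary 4 thus gives, with probability at least $1-\delta$,

$$
n(\hat\mu-\mu)^2\le z_{\delta/2}^2+C(1+L^2/n).
$$

In particular, one estimator has the sharp constant $\sqrt2$ throughout $1\ll L\ll n$.

For general $d$, the Chernoff bound $\gamma\{|x|^2>u\}\le(eu/d)^{d/2}e^{-u/2}$, valid for $u\ge d$, gives

$$
n|\hat\mu-\mu|^2\le2L+d\log(1+L/d)+C(d+L^2/n).
$$

The usual Gaussian benchmark $(\sqrt d+\sqrt{2L})^2$ exceeds $2L$ by a term of order $\sqrt{dL}$. Our bound is smaller than that benchmark when $d\ll L\ll(n^2d)^{1/3}$.

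### 3.2. Simultaneous contrasts

Let $\mathcal V$ be any set of unit vectors, and take $K=\{x:\sup_{v\in\mathcal V}|\langle v,x\rangle|\le r\}$. Corollary 4 yields simultaneous intervals for all $\langle v,\mu\rangle$, and hence for a contrast selected after seeing the data. The adjustment to the nominal level does not depend on the size or geometry of $\mathcal V$.

## 4. Conclusion

This paper measures the cost of heavy tails on the scale of error probabilities. Under a covariance bound, the logarithm of the ratio between true and Gaussian error probabilities can be kept to order $d+\log^2(1/\delta)/n$, and neither term can be removed. A single weighted average achieves this for every level and every convex region.

## Appendix A. Proofs

### A.1. Two lemmas

**Lemma A.1.** *Let $|h|\le b$ and $N=\sum_ih(X_i)-nP(e^h-1)$. For $\tau>0$, both $\mathbb P(N\ge\tau)$ and $\mathbb E(N-\tau)_+$ are at most $C_be^{-\tau}/\sqrt\tau$, where $C_b$ depends only on $b$.*

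*Proof.* Let $N'=\sum_ih(X_i)-n\log Pe^h$, so that $N'\ge N$. Let $dP_u\propto e^{uh}dP$, and let $\mathbb Q$ be the law of an i.i.d. sample from $P_1$. Then

$$
\mathbb P(N\ge\tau)\le\mathbb E_{\mathbb Q}\big[e^{-N'};\,N'\ge\tau\big].
$$

Put $V=n\operatorname{Var}_{P_1}h$. Since $dP_u/dP_1\le e^{2b}$ for $u\in[0,1]$,

$$
\mathbb E_{\mathbb Q}N'=n\int_0^1u\operatorname{Var}_{P_u}(h)\,du\le e^{2b}V/2.
$$

If $e^{2b}V\le\tau$, Chebyshev's inequality gives $\mathbb Q(N'\ge\tau)\le\min\{1,4/\tau\}\le2/\sqrt\tau$.

Otherwise, the Berry–Esseen theorem shows that $N'$ falls in any unit interval with $\mathbb Q$-probability at most $C(1+b)/\sqrt V\le C_b/\sqrt\tau$. We then sum over the intervals $[\tau+j,\tau+j+1)$, $j\ge0$.

This proves the first bound, and integrating it gives the second. ∎

Let $\omega(t)=t^2/(1+t)$ for $t\ge0$. This function is convex and increasing, and satisfies

$$
u\,\omega(t)\le\omega(ut)\le u^2\omega(t)\quad(u\ge1),\qquad\omega(t+t')\le2\omega(t)+2\omega(t').
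$$

With $\kappa=1/96$, define for $a\in[1/4,e^{3/2}]$

$$
F_a(t)=\log\{a+\chi(t)\},\qquad\chi(t)=\begin{cases}t/(1+\kappa t),&t\ge0,\\ \max\{t,-1/8\},&t<0.\end{cases}
$$

These functions are bounded by a universal constant.

**Lemma A.2.** *For $q\ge0$, $s=\min\{q,1\}$ and $t\in\mathbb R$:*

1. $F_a(q)\ge(1-s)\log a+s(1-s)+s^2/24$.
2. $e^{F_a(t)}\le a+t-\kappa\,\omega(t_+)+9\,\omega(t_-)$.
3. $F_a(t)\ge F_a(q)+F_a'(q)(t-q)-C(t-q)^2/(1+q)^2$.

*Proof.* For part 1, we have $\chi(q)\ge s-\kappa s^2$, so $F_a(q)\ge\log(a+s)-s^2/24$. It suffices to show that

$$
g:=\log(a+s)-(1-s)\log a-s(1-s)\ge s^2/12.
$$

Suppose $s\le3/4$. Concavity gives $\log(a+s)\ge(1-s)\log\{a/(1-s)\}$. Hence $g\ge(1-s)\{-\log(1-s)-s\}\ge s^2/8$.

Suppose $s\ge3/4$. Then $\partial g/\partial a=s(a+s-1)/\{a(a+s)\}\ge0$, so we may take $a=1/4$. This gives

$$
g\ge\log(1/4+s)+(1-s)(\log4-s)\ge0.8(s-3/4)+0.38(1-s)\ge1/12.
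$$

For part 2, note that $t-\chi(t)\ge\kappa\omega(t)$ when $t\ge0$, and that $\chi(t)=t$ on $[-1/8,0]$. When $t<-1/8$, we have $\chi(t)-t\le|t|\le9\omega(|t|)$.

For part 3, $F_a$ is continuously differentiable on $[-1/8,\infty)$, with $|F_a'(t)|+|F_a''(t)|\le C(1+|t|)^{-2}$ almost everywhere there. If $|t-q|\le(1+q)/8$, then $t\ge-1/8$ and Taylor's theorem gives the claim. Otherwise the claim follows from $|F_a|\le C$ and $|F_a'(q)|\le C/(1+q)$. ∎

### A.2. Proof of Proposition 2

Let $y(x)=\langle\lambda,x\rangle/\sqrt n$ and $H=1+y+y^2/3\ge1/4$. The function $\log H-y+y^2/6$ vanishes at $y=0$ and has derivative $y^3/(9H)$, so it is nonnegative. Also $y-y^2/6\le3/2$. Therefore $a(x)=\min\{H(x),e^{3/2}\}$ satisfies

$$
y-y^2/6\le\log a,\qquad nP(a-1)\le|\lambda|^2/3. \tag{5}
$$

*Step 1: A reference body.* Let $\mathcal A$ be the space of affine functions restricted to the support of $P$. It has dimension $k\le d+1$. The set

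$$
B=\{\ell\in\mathcal A:\ nP\omega(\ell^2)\le d\}
$$

is a symmetric convex body. Its norm satisfies $nP\omega(\ell^2)\ge d(\|\ell\|^2-1)$. We normalize Lebesgue measure on $\mathcal A$ so that $B$ has volume one.

Let $\zeta$ be uniform on $B$, and let $v(x)=\mathbb E\zeta(x)^2$. Jensen's inequality gives $nP\omega(v)\le d$. Moreover, $\mathbb E\zeta(x)^4\le Cv(x)^2$, because the $L^4$ and $L^2$ norms of a linear functional under a log-concave measure are comparable up to a universal constant (Borell, 1974).

*Step 2: Unbiased approximation.* Fix $q=\sum_jf_j^2\in\mathcal Q$. Let $\ell_1,\dots,\ell_r$ be independent copies of $\zeta+\sum_j\xi_jf_j$, where the $\xi_j$ are standard normal and independent of each other and of $\zeta$. Write $\mathbb E_q$ for expectation over $\boldsymbol\ell=(\ell_1,\dots,\ell_r)$. For every $q$, the density of $\boldsymbol\ell$ on $\mathcal A^r$ is at most one.

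The variable

$$
T_{\boldsymbol\ell}(x)=\frac1r\sum_{j=1}^r\ell_j(x)^2-v(x)
$$

has mean $q(x)$ and variance at most $C\{q(x)+v(x)\}^2/r$. By part 3 of Lemma A.2 and the boundedness of $F_a$, pointwise in $x$ and with $s=\min\{q,1\}$,

$$
\mathbb E_qF_a(T_{\boldsymbol\ell})\ge F_a(q)-C\min\left\{\frac{(q+v)^2}{r(1+q)^2},1\right\}\ge F_a(q)-\frac{C_1}rs^2-C_1\min\{v^2,1\}.
$$

Fix $r=\lceil48C_1\rceil$, a universal constant, and let

$$
h_{\boldsymbol\ell}=F_a(T_{\boldsymbol\ell})+C_1\min\{v^2,1\}.
$$

These functions are uniformly bounded and do not depend on the sample. Part 1 of Lemma A.2 and (5) give

$$
\mathbb E_qh_{\boldsymbol\ell}\ge(1-s)(y-y^2/6)+s(1-s)+s^2/48. \tag{6}
$$

*Step 3: Exponential moments.* Abbreviate $T=T_{\boldsymbol\ell}$. We have

$$
e^{h_{\boldsymbol\ell}}\le e^{F_a(T)}+C\omega(v),\qquad T_-\le v,\qquad\omega(\ell_j^2)\le2r^2\{\omega(T_+)+\omega(v)\}.
$$

Part 2 of Lemma A.2, (5) and Step 1 then yield

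$$
nP(e^{h_{\boldsymbol\ell}}-1)\le\frac{|\lambda|^2}3+nPT_{\boldsymbol\ell}-\pi(\boldsymbol\ell)+C_2d,\qquad\pi(\boldsymbol\ell):=c\,d\sum_{j=1}^r\|\ell_j\|^2. \tag{7}
$$

Let $N_{\boldsymbol\ell}=\sum_ih_{\boldsymbol\ell}(X_i)-nP(e^{h_{\boldsymbol\ell}}-1)$. Since $\mathbb E_qPT_{\boldsymbol\ell}=Pq$, displays (6) and (7) imply

$$
M_\lambda\le\sup_q\mathbb E_q[N_{\boldsymbol\ell}-\pi(\boldsymbol\ell)]+C_2d.
$$

*Step 4: Removing the supremum.* Put $\tau=t-C_2d-2$. We may assume $\tau\ge1$, since otherwise the claimed bound exceeds one for large $C$. If $M_\lambda\ge t$, some $q$ has $\mathbb E_q[N_{\boldsymbol\ell}-\pi(\boldsymbol\ell)-\tau]\ge1$. The density bound in Step 2 therefore gives

$$
\mathbf 1\{M_\lambda\ge t\}\le\int_{\mathcal A^r}\big(N_{\boldsymbol\ell}-\pi(\boldsymbol\ell)-\tau\big)_+\,d\boldsymbol\ell.
$$

Taking expectations and applying Lemma A.1,

$$
\mathbb P(M_\lambda\ge t)\le\frac{Ce^{-\tau}}{\sqrt\tau}\int e^{-\pi(\boldsymbol\ell)}d\boldsymbol\ell=\frac{Ce^{-\tau}}{\sqrt\tau}\left\{\frac{\Gamma(k/2+1)}{(cd)^{k/2}}\right\}^r.
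$$

The last factor is at most $e^{Cd}$ because $k\le2d$. Finally, $1+t\le Cd\,\tau$, which gives the stated bound. ∎

### A.3. Proof of Theorem 1

Problem (2) is translation invariant, so we may take $\mu=0$. Let

$$
W=\sqrt n\hat\mu,\qquad L=\log(1/\delta),\qquad\rho^2=d+L.
$$

We may assume $\rho^2\le c_0n$ for a small universal $c_0$. Otherwise either $L\le d$ or $L\ge c_0n/2$, and the claimed bound exceeds one for large $C$.

*Step 1: Optimality conditions.* For $m\in\mathbb R^d$, consider (2) with $\bar X_w$ replaced by $m$. This is a strictly feasible convex program. Its solution has a multiplier $A\succeq0$ such that, with $q(x)=(x-m)^\top A(x-m)$,

$$
1-w_i=\min\{q(X_i),1\}=s_i,\qquad n\operatorname{tr}A=\sum_iw_iq(X_i)=\sum_is_i(1-s_i).
$$

Since $P\in\mathcal P_d$ has mean zero,

$$
nPq\le(1+|m|^2)\sum_is_i(1-s_i). \tag{8}
$$

The weighted scatter about $m$ dominates the weighted scatter about $\bar X_w$. Thus any weights feasible at a fixed center are feasible for (2). This has two consequences. Write $S^2=\sum_i(1-\hat w_i)^2$.

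First, $S^2$ is at most the optimal value at $m=0$. By (4) and (8),

$$
S^2\le48M_0. \tag{9}
$$

Second, $\hat w$ solves the program at $m=\hat\mu$. The $\hat w$-weighted mean of the $y_i$ is $\bar y=\langle\lambda,W\rangle/n$, and $\sum_i\hat w_i(y_i-\bar y)^2\le|\lambda|^2$. Hence, with $s_i=1-\hat w_i$,

$$
\sum_i\hat w_i(y_i-y_i^2/6)\ge\Big(n-\sum_is_i\Big)(\bar y-\bar y^2/6)-|\lambda|^2/6.
$$

Combining this with (4), (8) and $\sum_is_i\le\sqrt nS$, we obtain for every $\lambda$

$$
M_\lambda\ge\langle\lambda,W\rangle-\frac{|\lambda|^2}2-\frac{\langle\lambda,W\rangle^2}{6n}+\frac{S^2}{48}-\frac S{\sqrt n}\big(|W|^2+|\langle\lambda,W\rangle|\big). \tag{10}
$$

*Step 2: Localization.* We claim that $\mathbb P(|W|>C\rho)\le3\delta$.

Let $\mathcal U$ be a $1/2$-net of the unit sphere with at most $5^d$ points, and let $b$ be a constant chosen below. By Proposition 2 and Hoeffding's inequality, each of the following events has probability at least $1-\delta$, with $C_3$ independent of $b$:

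- $M_0\le C_3\rho^2$.
- $M_{b\rho u}\le C_3\rho^2$ for all $u\in\mathcal U$.
- For each $u\in\mathcal U$, at least $n/2$ observations have $|\langle u,X_i\rangle|\le2$.

For the third event, the failure probability is at most $5^de^{-n/8}$.

Suppose all three hold. By (9), $S\le C_4\rho$, which is at most $\sqrt n/8$ for small $c_0$. The constraint in (2) implies that at most $n/4+\sum_is_i<n/2$ observations have $|\langle u,X_i-\hat\mu\rangle|>2$. Together with the third event, this gives $|\langle u,\hat\mu\rangle|\le4$ for all $u\in\mathcal U$. Thus $|W|\le8\sqrt n$.

Choose $u\in\mathcal U$ with $\langle u,W\rangle\ge|W|/2$, and take $\lambda=b\rho u$ with $b=32C_4$. For small $c_0$ we have $\langle\lambda,W\rangle/(6n)\le1/8$. Then (10) gives

$$
C_3\rho^2\ge\frac34\langle\lambda,W\rangle-\frac{b^2\rho^2}2-8C_4\rho|W|\ge\frac b8\rho|W|-\frac{b^2\rho^2}2.
$$

Hence $|W|\le R:=C\rho$, proving the claim.

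*Step 3: One cube.* If $|\lambda|\le R$ and $|W|\le R$, minimizing (10) over $S$ yields

$$
M_\lambda\ge\langle\lambda,W\rangle-|\lambda|^2/2-49R^4/n.
$$

Partition $\mathbb R^d$ into unit cubes, and consider the cubes $Q$ that meet $K^c\cap\{|x|\le R\}$. Let $\lambda_Q$ be a point of least norm in the closure of $Q\setminus K$, so that $|\lambda_Q|\le R$.

If $W\in Q\setminus K$, then $|W|\ge|\lambda_Q|$ and $|W-\lambda_Q|^2\le d$. Therefore $\langle\lambda_Q,W\rangle\ge|\lambda_Q|^2-d/2$. Put $\eta=d/2+49R^4/n$, and apply Proposition 2 at $t=|\lambda_Q|^2/2-\eta$. Since $1+|\lambda_Q|^2/2\le(1+t_+)(1+\eta)$,

$$
\mathbb P(W\in Q\setminus K,\ |W|\le R)\le e^{C\eta}\,\frac{e^{-|\lambda_Q|^2/2}}{1+|\lambda_Q|}. \tag{11}
$$

*Step 4: Summing over cubes.* Let $D_Q$ be the centered ball of radius $\sqrt d$, contracted by the factor $(1+|\lambda_Q|)^{-1}$ in the direction $\lambda_Q$. Its volume is at least $2^d/(1+|\lambda_Q|)$. On $\lambda_Q+D_Q$, the Gaussian density is at least

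$$
(2\pi)^{-d/2}\exp\big(-|\lambda_Q|^2/2-\sqrt d-d/2\big).
$$

The point $\lambda_Q$ is not interior to the convex set $K$. Some open half-space with $\lambda_Q$ on its boundary is therefore disjoint from $K$. By symmetry, that half-space contains half the volume of $\lambda_Q+D_Q$. It follows that

$$
\frac{e^{-|\lambda_Q|^2/2}}{1+|\lambda_Q|}\le e^{Cd}\,\gamma\big((\lambda_Q+D_Q)\setminus K\big).
$$

If $x\in\lambda_Q+D_Q$, then $Q$ lies in the ball of radius $2\sqrt d$ about $x$. That ball has volume at most $e^{Cd}$, so each $x$ is counted at most $e^{Cd}$ times. Summing (11) and using Step 2,

$$
\mathbb P(W\notin K)\le3\delta+e^{C\eta}\delta.
$$

Since $d\le n$, we have $\eta\le C(d+L^2/n)$. ∎

### A.4. Proof of Theorem 3

*Part (a), Step 1: A Poisson problem.* Let $p_\nu$ be the Poisson mass function with mean $\nu$. For $f:\{0,1,\dots\}\to\mathbb R$, rational $\nu\in(0,1]$ and rational $\theta\ne0$, define

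$$
R_{\nu,\theta}(f)=\sum_{j\ge0}p_\nu(j)\,e^{\theta(f(j)-\nu)-\theta^2/2}.
$$

No $f$ has $R_{\nu,\theta}(f)\le1$ for all such pairs. If one did, Jensen's inequality and $\theta\to0^\pm$ would give $\sum_jp_\nu(j)f(j)=\nu$. Uniqueness of power series would then force $f(j)=j$. But this function has $R_{1,1}(f)=\exp(e-5/2)>1$.

Consequently, there are a finite set $J$ of pairs and an $\varepsilon>0$ such that $\max_JR_{\nu,\theta}(f)\ge1+3\varepsilon$ for all $f$. Otherwise some sequence $f_m$ would satisfy $\limsup_mR_{\nu,\theta}(f_m)\le1$ for every pair. The pairs $(1,\pm1)$ bound this sequence pointwise. A pointwise subsequential limit would contradict the preceding paragraph, by Fatou's lemma.

Each $R_{\nu,\theta}$ is convex in $f$. The separating hyperplane theorem thus gives a probability vector $\beta$ on $J$ such that $\sum_J\beta_{\nu,\theta}R_{\nu,\theta}(f)\ge1+3\varepsilon$ for every bounded $f$. Choose $f(j)$ nearly optimally for $j\le j_0$ and equal to zero for $j>j_0$. For large $j_0$, this yields

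$$
\sum_{j=0}^{j_0}\ \inf_{x\in\mathbb R}\ \sum_J\beta_{\nu,\theta}\,p_\nu(j)\,e^{\theta(x-\nu)-\theta^2/2}\ge1+2\varepsilon. \tag{12}
$$

*Step 2: Embedding.* Draw $(\nu_l,\theta_l)$, $l=1,\dots,d$, independently from $\beta$. From now on, $\nu$ and $\theta$ denote the resulting vectors. For small $h>0$, let

$$
X_i=m/\sqrt n+\sqrt{1-h^2}\,Z_i+h\sqrt n\,B_i.
$$

Here $Z_i\sim N(0,I)$ and $B_{il}\sim\operatorname{Bernoulli}(\nu_l/n)$, all independent. Given $(m,\nu)$, this law belongs to $\mathcal P_d$, and $\sqrt n\mu=m+h\nu$.

Reveal the $B_i$ to the estimator, which can only help it. Give $m$ an independent centered isotropic Gaussian prior, chosen so that its posterior covariance is $\sigma_h^2I$ with $\sigma_h^2=1-h^2-h^3$. Let $\hat m$ be the posterior mean. Under the posterior, $m$ is independent of $(\nu,\theta)$. The posterior of $(\nu,\theta)$ depends only on the counts $\sum_iB_i$.

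Let $z=|\theta|/h$ and $K_\theta=\{w:\langle\theta,w\rangle\le z|\theta|\}$, so that $\gamma(K_\theta^c)=\bar\Phi(z)$. Write $x=(\sqrt n\tilde\mu-\hat m)/h$ and $b=\langle\theta,x-\nu\rangle$. Condition on the data, the estimator's randomization and $(\nu,\theta)$. The probability that $\sqrt n(\tilde\mu-\mu)\notin K_\theta$, divided by $\gamma(K_\theta^c)$, is then

$$
G_{h,\theta}(b)=\frac{\bar\Phi\big((z-b/z)/\sigma_h\big)}{\bar\Phi(z)}.
$$

As $h\to0$, this converges to $e^{b-|\theta|^2/2}$. By monotonicity in $b$, the convergence is uniform after both functions are capped at any fixed height.

Fix a count vector in $\{0,\dots,j_0\}^d$. Its binomial probabilities converge to the Poisson ones as $n\to\infty$. Its contribution to the prior mean of the ratio is at least an infimum over $x$ of a finite weighted sum of the $G_{h,\theta}$. A sufficiently high cap does not change the limiting infimum, and that infimum factorizes over coordinates.

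Summing over count vectors and using (12), the prior mean of the ratio is at least $(1+\varepsilon)^d$ for all small $h$ and large $n$, uniformly over estimators. Some value of $(m,\nu,\theta)$ therefore attains this ratio. Finally, fix $h$ so small that the finitely many values of $\bar\Phi(z)$ are below $\delta_0$, and let $\delta_1$ be the smallest of them.

*Part (b).* It suffices to take $d=1$, since the other coordinates may be set to zero. Let $\Delta=z/\sqrt n\le1$. Let $P_\pm$ be the laws on $\{\pm\sqrt{1+\Delta^2}\}$ with means $\pm\Delta$. Both have variance one.

If $T$ is a sum of $n$ independent uniform signs, direct calculation gives

$$
P_-^n(\tilde\mu\ge0)+P_+^n(\tilde\mu<0)\ge\sum_x\min\{P_+^n(x),P_-^n(x)\}=(1+\Delta^2)^{-n/2}\,\mathbb E\,e^{-|T|\operatorname{arsinh}\Delta}.
$$

Since $1\le1/\Delta\le\sqrt n$, the expectation is at least $e^{-1}\mathbb P(|T|\le1/\Delta)\ge c/z$, by Stirling's formula. Also $\log(1+\Delta^2)\le\Delta^2-\Delta^4/4$. The right side is therefore at least $c\,\bar\Phi(z)e^{z^4/(8n)}$.

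The claim follows with $P_-$ and $K=(-\infty,z)$, or with $P_+$ and $K=[-z,\infty)$. ∎

### A.5. Proof of Corollary 4

Let $C_0$ be the constant in Theorem 1. Put $E=d+L^2/n$ and $L'=L+3C_0E$. If $d+L\le cn$ with $c$ small, then $18C_0^2E\le n$. Hence

$$
d+\frac{L'^2}n\le d+\frac{2L^2}n+\frac{18C_0^2E^2}n\le3E.
$$

For a convex set with $\gamma(K^c)=e^{-L'}$, Theorem 1 bounds the error probability by $e^{-L'+3C_0E}=\delta$. ∎
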